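\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\sat}{\operatorname{sat}}
\newcommand{\agr}{\operatorname{agr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\T}{\intercal}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Optimal Relaxations for Stable Set and Set Cover]{Boolean Formulas Give Optimal Relaxations\\ for Stable Set and Set Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

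\begin{abstract}
How well can a convex relaxation of a given size approximate a combinatorial problem, if it may depend on the instance in any way but not on the weights?
For stable sets in $n$-vertex graphs, polynomial-size relaxations are known to achieve integrality gap $O(\sqrt n)$, and known not to achieve a constant gap.

We show that the answer is $n^{1/2-o(1)}$, for linear and semidefinite relaxations alike.
More generally, for every fixed $\gamma\in(0,1)$, the best worst-case gap at size $2^{n^\gamma}$ is $n^{(1-\gamma)/2\pm o(1)}$.
For set cover with $n$ elements and quasi-polynomially many sets, it is $(1-\gamma\pm o(1))\ln n$.

The optimal relaxations can be obtained by evaluating Boolean formulas on convex sets, a procedure of Fiorini, Huynh and Weltge.
The matching lower bounds come from a lifting theorem for semidefinite factorizations over large alphabets.
\end{abstract}

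\maketitle

\section{Introduction}
A standard way to approximate an optimization problem over a set $S\subseteq\{0,1\}^d$ is to optimize over a \emph{relaxation} of $S$, that is, a convex set $Q\supseteq S$.
One would like $Q$ to have a small linear or semidefinite extended formulation, and a small integrality gap for all nonnegative weights.
It is a basic problem to determine the best gap available at a given size.
Here $Q$ may depend on $S$ arbitrarily, and the time needed to find it is not counted.

For constraint satisfaction problems, much is known.
Chan, Lee, Raghavendra \& Steurer~\cite{CLRS}, Lee, Raghavendra \& Steurer~\cite{LRS} and Kothari, Meka \& Raghavendra~\cite{KMR} showed how lower bounds for the standard hierarchies carry over to all relaxations.
Very recently, exponential semidefinite lower bounds were obtained for the matching polytope~\cite{OpenAI} and, by Kothari \& Lin~\cite{KL}, for constraint satisfaction problems.

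Less is known about problems whose gap grows with the instance, where the hierarchies need not be optimal.
The foremost example is the stable set problem in an $n$-vertex graph.
Bazzi, Fiorini, Pokutta \& Svensson~\cite{BFPS} proved that polynomial-size linear or semidefinite relaxations cannot achieve a constant gap.
Adapting an argument of Feige \& Jozeph~\cite{FJ}, they also gave linear-size relaxations with gap $O(\sqrt n)$.
This is better than what the Lasserre hierarchy guarantees, see Braun, Pokutta \& Roy~\cite{BPR}.
To our knowledge, the right exponent has remained open, even for linear relaxations.\footnote{The lower bound $n^{1-\varepsilon}$ of Braverman \& Moitra~\cite{BM} concerns a more restrictive model, in which a single linear program has to serve all $n$-vertex graphs.}

A second example is set cover with $n$ elements.
Cygan, Kowalik \& Wykurz~\cite{CKW} gave an algorithm with ratio about $(1-\gamma)\ln n$ and running time about $2^{n^\gamma}$.
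Chlamt\'a\v{c}, Friggstad \& Georgiou~\cite{CFG} nearly matched this with linear programs that depend on the weights, and showed that the Sherali-Adams hierarchy does not achieve it without such a dependence.
We are not aware of a matching lower bound for arbitrary relaxations.

In this work, we determine both trade-offs.
For every fixed $\gamma\in(0,1)$, the best worst-case gap of relaxations of size $2^{n^\gamma}$ is
\[
 n^{(1-\gamma)/2\pm o(1)}\ \text{ for stable set},\qquad (1-\gamma\pm o(1))\ln n\ \text{ for set cover},
\]
see Theorems~\ref{thmStable} and~\ref{thmCover}.
The upper bounds are attained by linear relaxations, and the lower bounds hold for semidefinite ones.
In particular, the exponent for polynomial-size relaxations of stable set is $1/2$.
For set cover we allow quasi-polynomially many sets, and our hard instances do have that many.

For the set cover upper bound we use the idea of Fiorini, Huynh \& Weltge~\cite{FHW} to evaluate a Boolean formula on convex sets, reading $\wedge$ as intersection and $\vee$ as convex hull of the union, and to iterate.
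They used it to capture all inequalities of bounded pitch.
We show that both optimal relaxations above can be expressed in this way.
For set cover, for instance, it suffices to iterate the formula which says that each element lies in a chosen set.

Most of the work lies in proving that nothing does better.
For this we convert pseudo-expectations into lower bounds on semidefinite factorizations.
To reach the exponent $1/2$, we need variables that range over an alphabet of polynomial size, but we can afford to replace each variable by only very few copies.
Theorem~\ref{thmLifting} needs a logarithmic number.
It belongs to the line of work~\cite{CLRS,LRS,KMR,OpenAI,KL}, and combining a random restriction with an entropy argument is an idea of~\cite{CLRS,LRS}.
We claim no priority for exponential semidefinite lower bounds as such, and our proof may overlap with those in~\cite{OpenAI,KL}.
It does not rely on them.

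Section~\ref{secDescription} describes the relaxations.
Section~\ref{secMeasuring} introduces the notions with which we compare them to arbitrary ones.
The lifting theorem is proved in Section~\ref{secMain}, and the two trade-offs are derived in Section~\ref{secApplications}.

\section{Description of the relaxations}\label{secDescription}
A convex set has \emph{linear size} at most $r$ if it is an affine image of a polyhedron defined by $r$ inequalities.
It has \emph{semidefinite size} at most $r$ if it is an affine image of the solution set of an $r\times r$ linear matrix inequality.
The former implies the latter.
A relaxation $Q$ of $S$ has \emph{gap at most $\rho$} if, for all $c\ge0$,
\[
 \sup_{x\in Q}c^\T x\le\rho\max_{x\in S}c^\T x,\qquad\text{respectively}\qquad \inf_{x\in Q}c^\T x\ge\frac1\rho\min_{x\in S}c^\T x,
\]
according as $S$ consists of the stable sets of a graph or the covers of a set cover instance.
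Throughout, $\log$ has base $2$.
We use the Chernoff bound in the following form: a binomial variable with mean at most $a/6$ is at least $a$ with probability at most $2^{-a}$.

We consider Boolean formulas $\phi$ in which only variables are negated, and write $|\phi|$ for the number of occurrences of variables.

\begin{defn}[\cite{FHW}]
For a convex set $Q\subseteq[0,1]^d$, the set $\phi(Q)$ is the value of $\phi$ when $x_i$ stands for $\{x\in Q:x_i=1\}$, $\neg x_i$ for $\{x\in Q:x_i=0\}$, $\wedge$ for intersection, and $\vee$ for the convex hull of the union.
We write $\phi^\ell$ for the $\ell$-fold iterate.
\end{defn}

It is shown in~\cite{FHW} that $\phi(Q)$ is a subset of $Q$ containing every $0/1$-point of $Q$ that satisfies $\phi$, and that, for a polytope $Q$, the linear size of $\phi(Q)$ is at most $|\phi|$ times that of $Q$.

\begin{prop}\label{propCover}
Consider a set cover instance with $n$ elements and sets $X_1,\dots,X_d$, and let $\phi:=\bigwedge_{e}\bigvee_{j:e\in X_j}x_j$.
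For every $\ell\in[n]$, the relaxation $\phi^\ell([0,1]^d)$ has linear size at most $2d(nd)^\ell$ and gap at most $\ln(n/\ell)+2$.
\end{prop}
\begin{proof}
The size bound holds because $|\phi|\le nd$.
For a set $Y$ of elements, let $P_Y$ be the convex hull of the $0/1$-vectors that cover $Y$.
We show by induction on $i$ that $Q_i:=\phi^i([0,1]^d)$ is contained in $P_Y$ whenever $|Y|\le i$.
This is clear for $Y=\emptyset$.
Otherwise, pick $e\in Y$.
Then $Q_i$ lies in the convex hull of the sets $\{x\in Q_{i-1}:x_j=1\}$ with $e\in X_j$.
Each of them lies in the face $x_j=1$ of $P_{Y\setminus\{e\}}$, all of whose vertices cover $Y$.

Now let $x\in Q_\ell$ and $c\ge0$.
Choose each set $X_j$ independently with probability $\min\{1,x_j\ln(n/\ell)\}$.
Since $\sum_{j:e\in X_j}x_j\ge1$ for each $e$, the expected number of uncovered elements is at most $\ell$.
They can thus be split into groups of size at most $\ell$, with at most two groups in expectation.
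For each group $Y$ we have $x\in P_Y$, so $Y$ can be covered at cost at most $c^\T x$.
\end{proof}

The next proposition combines a formula with the greedy step used in~\cite{FJ,BFPS}.

\begin{prop}\label{propStable}
For every $n$-vertex graph and every integer $\ell$ with $4+\log n\le\ell\le n$, there is a formula $\phi$ such that $\phi([0,1]^n)$ is a relaxation of the stable sets with linear size $n^{O(\ell)}$ and gap at most $8\sqrt{n/\ell}$.
\end{prop}
\begin{proof}
Remove stable sets of size greater than $\sqrt{n\ell}$ for as long as possible.
At most $\sqrt{n/\ell}$ sets are removed.
Color the remaining vertices at random with $b:=\lceil6\sqrt{n/\ell}\rceil$ colors.
A given stable set has more than $\ell$ vertices in some color class with probability at most $b2^{-\ell}\le1/2$.
Hence there are $n+1$ colorings such that, for every stable set, one of them has at most $\ell$ vertices of that set in each class.
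Let
\[
 \phi:=\bigvee_{\text{colorings}}\ \ \bigwedge_{\text{classes }X}\ \ \bigvee_{\substack{I\subseteq X\text{ stable}\\|I|\le\ell}}\ \ \bigwedge_{v\in X\setminus I}\neg x_v,
\]
where an empty conjunction stands for $x_1\vee\neg x_1$.
Every stable set satisfies $\phi$, and $|\phi|=n^{O(\ell)}$.

Each point of $\phi([0,1]^n)$ is a convex combination of points whose restrictions to the classes of one coloring all lie in the stable set polytope.
Their restrictions to the removed sets lie in that polytope too.
So the gap is at most $b+\sqrt{n/\ell}\le8\sqrt{n/\ell}$.
\end{proof}

\section{Measuring the strength: Factorizations and pseudo-expectations}\label{secMeasuring}
A \emph{factorization of order $r$} of a matrix $(m_{ij})$ consists of positive semidefinite (psd) $r\times r$ matrices $A_i,B_j$ with $m_{ij}=\Tr(A_iB_j)$.
We use the standard factorization theorem in the following form.

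\begin{lem}[\cite{FMPTW,GPT}]\label{lemFactor}
Let $Q$ have semidefinite size at most $r$.
For finitely many affine functions $g_i$ that are nonnegative on $Q$, and finitely many points $x_j\in Q$, the matrix $(g_i(x_j))$ has a factorization of order $r+1$.
\end{lem}

Let $q$ be a prime, $\F:=\F_q$ and $\omega:=e^{2\pi\mathrm{i}/q}$.
The characters of $\F^N$ are the functions $\chi_\alpha(z)=\omega^{\langle\alpha,z\rangle}$.
The \emph{degree} of $\chi_\alpha$ is the number $|\alpha|$ of nonzero entries of $\alpha$.
For a function $g$ on $\F^N$, we write $g^{\le D}$, $g^{=D}$ and $g^{>D}$ for the corresponding parts of its Fourier expansion.
They are real if $g$ is real.
The same notation applies entrywise to matrix-valued functions.

\begin{defn}
A \emph{pseudo-expectation of level $D$} is a linear functional $\pE$ on the functions on $\F^N$ that is real on real functions and satisfies $\pE1=1$, $|\pE\chi_\alpha|\le1$ for all $\alpha$, and $\pE g^2\ge0$ for all real $g$ of degree at most $D$.
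\end{defn}

Our pseudo-expectations come from systems of linear constraints.
For $\kappa\le k\le q$, let $C\subseteq\F^k$ consist of the evaluations of all polynomials of degree less than $\kappa$ at $k$ fixed distinct points.
Then $|C|=q^\kappa$.
Any $\kappa$ coordinates of a word of $C$ can be prescribed, so every nonzero word of $C^\perp$ has more than $\kappa$ nonzero entries.
Let $T_1,\dots,T_m$ be ordered $k$-subsets of $[N]$ and let $b_1,\dots,b_m\in\F^k$.
The $j$-th \emph{constraint} requires $z|_{T_j}\in b_j+C$, and $\sat(z)$ denotes the number of constraints satisfied by $z\in\F^N$.

The argument below is due to Grigoriev~\cite{Gri} and Schoenebeck~\cite{Sch}; see~\cite{Tul,BCGVZ} for codes over larger fields.
We include it because we need growing parameters.

\begin{lem}\label{lemSystem}
Let $t,g,k,N$ be positive integers with $\kappa:=4(t+1)\le k\le q$, $k\mid N$ and $gk\ge\log N$.
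Put $m:=gN$, and suppose that
\[
 D:=\left\lfloor\frac{N}{2k^2(20gk^2)^{1/t}}\right\rfloor\ge2.
\]
Then there are $T_1,\dots,T_m$ such that each $i\in[N]$ lies in at most $6gk$ of them and, for every choice of $b_1,\dots,b_m$, some pseudo-expectation of level $D$ satisfies $\pE\sat=m$.
\end{lem}
\begin{proof}
Split $[N]$ into $k$ equal groups, and let each $T_j$ pick one random member of each group.
The bound $6gk$ fails with probability at most $N2^{-6gk}\le1/2$.
Suppose that some $s\le D$ of the sets cover fewer than $(k-t-1)s$ indices.
Then $(t+1)s$ of their $ks$ picks repeat an earlier pick, and each pick does so with conditional probability at most $sk/N$.
Since $\binom{ks}{(t+1)s}\le(2k)^{(t+1)s}$, this event has probability at most
\[
 \sum_{s=1}^D\Big(\frac{egN}{s}\Big)^s\Big(\frac{2k^2s}{N}\Big)^{(t+1)s}
 =\sum_{s=1}^D\Big(2egk^2\Big(\frac{2k^2s}{N}\Big)^t\Big)^s\le\sum_{s\ge1}\Big(\frac e{10}\Big)^s<\frac12 .
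\]
Fix sets for which neither event occurs.

For $y=(y_1,\dots,y_m)\in(C^\perp)^m$, let $|y|$ count the nonzero $y_j$, and let $\alpha(y)\in\F^N$ be the sum of the words $y_j$, each placed on $T_j$.
If $|y|=s\le D$, then at most $2(t+1)s$ of the $ks$ positions involved carry an index that occurs more than once.
Therefore
\begin{equation}\label{eqExpand}
 |\alpha(y)|\ge\kappa s-2(t+1)s\ge4|y|\qquad\text{whenever }|y|=s\le D.
\end{equation}
Set $\pE\chi_\alpha:=\omega^{\langle y,b\rangle}$ if $\alpha=\alpha(y)$ for some $y$ with $|y|\le D/2$, and $\pE\chi_\alpha:=0$ otherwise.
Such a $y$ is unique by~\eqref{eqExpand}.
Only the condition on squares needs to be checked.

For $\alpha,\alpha'$ of degree at most $D$, write $\alpha\sim\alpha'$ if $\pE\chi_{\alpha-\alpha'}\ne0$.
If $y$ witnesses $\alpha\sim\alpha'$ and $y'$ witnesses $\alpha'\sim\alpha''$, then $|y+y'|\le D$ and $|\alpha(y+y')|\le2D$, so $|y+y'|\le D/2$ by~\eqref{eqExpand}.
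Thus $\sim$ is an equivalence relation, and $\pE\chi_{\alpha-\alpha''}=\pE\chi_{\alpha-\alpha'}\cdot\pE\chi_{\alpha'-\alpha''}$ within each class.
For a real function $f$ of degree at most $D$ we get
\[
 \pE f^2=\sum_{\alpha_0}\Big|\sum_{\alpha\sim\alpha_0}\hat f(\alpha)\,\pE\chi_{\alpha-\alpha_0}\Big|^2\ge0,
\]
where $\alpha_0$ runs through representatives of the classes.
Finally, the indicator of the $j$-th constraint is the average of $\omega^{\langle y_j,z|_{T_j}-b_j\rangle}$ over $y_j\in C^\perp$, and $\pE$ maps each of these functions to $1$.
\end{proof}

\section{Main results}\label{secMain}
In this section, we turn a pseudo-expectation into a lower bound on factorizations.
Let $N\ge2$.
We replace each variable by a block of $M$ variables, so that $x=(x_1,\dots,x_N)\in(\F^M)^N$.
For $p\in[M]^N$ we write $x_p:=(x_{1,p_1},\dots,x_{N,p_N})\in\F^N$.
The \emph{pattern matrix} of $f:\F^N\to\R$, as in Sherstov~\cite{She}, has rows $(p,w)\in[M]^N\times\F^N$, columns $x$, and entries $f(x_p-w)$.

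Our plan is to find a $p$ for which the column factors, averaged over the coordinates outside $p$, have a square root that is very nearly of low degree.
We build it one block at a time, guided by a potential.
Put
\[
 \eta:=\frac1{\log(Nq)}\le\frac12,\qquad\Phi(X):=\Tr X^{1+\eta},\qquad\Ent(G):=\E\Phi(G)-\Phi(\E G),
\]
where $X$ is a psd matrix and $G$ is a random psd matrix with finitely many values.
We have $\Ent(G)=\E\Delta(G,\E G)$ for
\[
 \Delta(X,Y):=\Phi(X)-\Phi(Y)-(1+\eta)\Tr\big(Y^\eta(X-Y)\big).
\]
We start with a known property of such entropies, see Chen \& Tropp~\cite{CT}.

\begin{lem}\label{lemSuper}
If $G$ is a function of independent variables $\xi_1,\dots,\xi_M$, then
\[
 \sum_{j=1}^M\Ent(\E[G\mid\xi_j])\le\Ent(G).
\]
\end{lem}
\begin{proof}
Let $X$ be positive definite with eigenvalues $\lambda_i$, and let $K$ be symmetric.
In an eigenbasis of $X$, the second derivative of $\Phi$ is
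\[
 \Phi''(X)[K,K]=(1+\eta)\sum_{i,j}K_{ij}^2\frac{\lambda_i^\eta-\lambda_j^\eta}{\lambda_i-\lambda_j}
 =(1+\eta)\eta\int_0^1\big\langle K,X_s^{\eta-1}K\big\rangle\,ds,
\]
where $X_s$ is the operator $K\mapsto sXK+(1-s)KX$, and the quotient is read as a derivative if $\lambda_i=\lambda_j$.
The operator $X_s^{\eta-1}$ is a fixed positive multiple of $\int_0^\infty\tau^{\eta-1}(X_s+\tau I)^{-1}d\tau$, and $\langle K,Z^{-1}K\rangle$ is jointly convex in $K$ and $Z\succ0$.
So $\Phi''(X)[K,K]$ is jointly convex in $(X,K)$.
By Taylor's formula,
\[
 \Delta(X,Y)=\int_0^1(1-s)\,\Phi''\big(Y+s(X-Y)\big)[X-Y,X-Y]\,ds
\]
is jointly convex too, and by continuity this extends to singular matrices.
Hence $\Ent$ is a convex functional of $G$.

Let $G_j:=\E[G\mid\xi_1,\dots,\xi_j]$.
The difference $\E\Phi(G_j)-\E\Phi(G_{j-1})$ is the average over $\xi_1,\dots,\xi_{j-1}$ of the entropy of $G_j$ as a function of $\xi_j$.
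By convexity and independence, it is at least $\Ent(\E[G\mid\xi_j])$.
Summing over $j$ gives the claim.
\end{proof}

Next, we bound the cost of amplifying the non-constant part of a square root.

\begin{lem}\label{lemAmplify}
Let $Y:=\E G$ and $V:=Y-(\E G^{1/2})^2$.
For every $L\ge1$,
\[
 \Phi\big(Y+(L-1)V\big)\le\Phi(Y)+\frac{2L^2}{\eta}\Ent(G).
\]
\end{lem}
\begin{proof}
We have $V=\E(G^{1/2}-\E G^{1/2})^2$, so $0\preceq V\preceq Y$.
Thus $X:=Y+(L-1)V$ satisfies $X\preceq LY$, and $X^\eta\preceq LY^\eta$ because the $\eta$-th power is operator monotone.
Since $\Phi$ is convex,
\[
 \Phi(X)-\Phi(Y)\le(1+\eta)(L-1)\Tr(X^\eta V)\le2L^2\Tr(Y^\eta V).
\]
Moreover $\E(G^{1/2}-Y^{1/2})^2=V+(\E G^{1/2}-Y^{1/2})^2\succeq V$.
It therefore suffices to show that, for each value of $G$,
\[
 \Delta(G,Y)-\eta\Tr\big(Y^\eta(G^{1/2}-Y^{1/2})^2\big)\ge0.
\]
Take orthonormal eigenbases $(u_i)$ of $G$ and $(v_j)$ of $Y$, with eigenvalues $a_i$ and $b_j$.
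The left-hand side equals
\[
 \sum_{i,j}\langle u_i,v_j\rangle^2\Big(a_i^{1+\eta}+2\eta\,a_i^{1/2}b_j^{\eta+1/2}-(1+2\eta)\,a_ib_j^\eta\Big).
\]
Each term is nonnegative by the inequality of arithmetic and geometric means, with weights $1/(1+2\eta)$ and $2\eta/(1+2\eta)$.
\end{proof}

For a matrix-valued function $R$ on $\F^N$, let $\|R\|_s:=(\E_z\|R(z)\|_F^s)^{1/s}$, where $\|\cdot\|_F$ is the Frobenius norm.
Expectations over $x$, $z$ and $w$ are uniform.

\begin{prop}\label{propRoot}
Let $L\ge4$ and $M\ge2L^2\log(Nq)$.
For each $x\in(\F^M)^N$, let $B(x)$ be a psd $r\times r$ matrix of trace at most $1$.
Then there are $p\in[M]^N$ and real matrices $R(z)$, $z\in\F^N$, such that
\[
 R(z)^\T R(z)=\E[B(x)\mid x_p=z]\qquad\text{and}\qquad\|R^{>D}\|_2^2\le r\,(2/L)^D\quad\text{for all }D.
\]
\end{prop}
\begin{proof}
Let $\Pi$ be the orthogonal projection of $\R^\F$ onto the constant vectors.
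Put $W:=\Pi+\sqrt L\,(I-\Pi)$ and $a_\zeta:=\sqrt q\,W^{-1}e_\zeta$ for $\zeta\in\F$.
We choose $p_1,\dots,p_N$ in turn.
Along the way we construct psd matrices $G_i=G_i(x_{i+1},\dots,x_N)$ on $\R^r\otimes(\R^\F)^{\otimes i}$ such that $\E\Phi(G_i)\le1$ and, for all $z_1,\dots,z_i\in\F$ and $J:=I\otimes a_{z_1}\otimes\dots\otimes a_{z_i}$,
\begin{equation}\label{eqRecover}
 J^\T G_iJ=\E\big[B(x)\mid x_{1,p_1}=z_1,\dots,x_{i,p_i}=z_i,\ x_{i+1},\dots,x_N\big].
\end{equation}
We start with $G_0:=B$.

Suppose that $G_{i-1}$ is given.
Fix $x_{i+1},\dots,x_N$, write $G$ for $G_{i-1}$ as a function of $x_i$, and let $Y:=\E G$.
For $j\in[M]$, put $S_\zeta:=\E[G\mid x_{i,j}=\zeta]^{1/2}$ and
\[
 U_j:=\frac1{\sqrt q}\sum_{\zeta\in\F}S_\zeta\otimes(e_\zeta^\T W).
\]
Then $U_j(I\otimes a_\zeta)=S_\zeta$.
So, whichever $j$ we take as $p_i$, the matrix $G_i:=U_j^\T U_j$ satisfies
\[
 (I\otimes a_\zeta)^\T G_i(I\otimes a_\zeta)=\E[G\mid x_{i,j}=\zeta],
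\]
and~\eqref{eqRecover} follows from the previous step by linearity.
The nonzero eigenvalues of $U_j^\T U_j$ are those of $U_jU_j^\T$.
Since $W^2=LI-(L-1)\Pi$, we have
\[
 U_jU_j^\T=LY-(L-1)(\E_\zeta S_\zeta)^2=Y+(L-1)\big(Y-(\E_\zeta S_\zeta)^2\big).
\]
Lemma~\ref{lemAmplify}, applied to $\E[G\mid x_{i,j}]$, and Lemma~\ref{lemSuper} now give
\[
 \frac1M\sum_{j=1}^M\Phi(U_j^\T U_j)\le\Phi(Y)+\frac{2L^2}{\eta M}\Ent(G)\le\E\Phi(G).
\]
Averaging over $x_{i+1},\dots,x_N$, we find a single index $p_i$ for which $\E\Phi(G_i)\le1$.

At the end, we have a fixed matrix $G_N$ with $\Phi(G_N)\le1$.
Let
\[
 R(z):=G_N^{1/2}(I\otimes a_{z_1}\otimes\dots\otimes a_{z_N})=q^{N/2}G_N^{1/2}\big(I\otimes(W^{-1})^{\otimes N}e_z\big).
\]
The first assertion is~\eqref{eqRecover}.
For the second, let $\Pi_s$ be the projection $g\mapsto g^{=s}$ on $\R^{\F^N}$.
It is symmetric, its rank is at most $(Nq)^s$, and $W^{\otimes N}$ acts on its range as $L^{s/2}$.
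Hence $R^{=s}(z)=q^{N/2}L^{-s/2}G_N^{1/2}(I\otimes\Pi_se_z)$.
By H\"older's inequality for traces and the choice of $\eta$,
\[
 \|R^{=s}\|_2^2=L^{-s}\Tr\big(G_N(I\otimes\Pi_s)\big)\le L^{-s}\big(r(Nq)^s\big)^{\eta/(1+\eta)}\le r\,(2/L)^s.
\]
It remains to sum over $s>D$, using $2/L\le1/2$.
\end{proof}

We also need an inequality of Bourgain~\cite{Bou}, see~\cite[Theorem~10.39]{ODo}: there is an absolute constant $\beta\ge1$, independent of $q$ and $N$, such that $\|g^{\le D}\|_8\le\beta^D\|g\|_8$ for every real function $g$ on $\F^N$.
It extends to matrix-valued functions $R$.
Indeed, apply it to $g(z)=\langle\Gamma,R(z)\rangle$ for a standard Gaussian matrix $\Gamma$, take eighth powers, and average over $\Gamma$.
We can now prove the lifting theorem.

\begin{thm}\label{thmLifting}
There is an absolute constant $c_0$ with the following property.
Let $f:\F^N\to[0,1]$, and suppose that $\pE f\le-\theta<0$ for some pseudo-expectation of level $D\ge1$.
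If $M\ge c_0\log(Nq)$, then every factorization of the pattern matrix of $f$ has order at least $\sqrt\theta\,2^{D/2}$.
\end{thm}
\begin{proof}
Put $L:=2(8\beta^2)^6$ and $c_0:=2L^2$.
Let $f(x_p-w)=\Tr(A(p,w)B(x))$ be a factorization of minimum order $r$.

We first rescale it, in the spirit of~\cite{BDP}.
By minimality, the ranges of the $B(x)$ span $\R^r$.
So the matrix of largest determinant in their convex hull is positive definite, and after a change of basis it is $I$.
First-order optimality gives $\Tr B(x)\le r$ for all $x$.
Also $\Tr A(p,w)\le1$, since this trace is a convex combination of values of $f$.
Moving a factor $r$, we may assume that $\Tr B(x)\le1$ and $\Tr A(p,w)\le r$.

Take $p$ and $R$ from Proposition~\ref{propRoot}.
Averaging the factorization over all $x$ with $x_p=z+w$ yields, for all $z$ and $w$,
\[
 f(z)=\big\|R^{\le D}(z+w)A(p,w)^{1/2}\big\|_F^2+\Tr\big(A(p,w)K(z+w)\big),
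\]
where $K:=R^\T R-(R^{\le D})^\T R^{\le D}$.
As a function of $z$, the first term is a sum of squares of functions of degree at most $D$.
Applying $\pE$ in the variable $z$, we obtain $\theta\le r\|\pE K(\cdot+w)\|_F$ for every $w$.
The function $w\mapsto\pE K(\cdot+w)$ has Fourier coefficients $\hat K(\alpha)\,\pE\chi_\alpha$.
By Parseval's identity, it follows that $\theta\le r\|K\|_2$.

We have $\|R(z)\|_F\le1$ for all $z$, so $\|R^{\le D}\|_8\le\beta^D$ and $\|R^{>D}\|_8\le2\beta^D$.
Since $K=R^\T R^{>D}+(R^{>D})^\T R^{\le D}$, H\"older's inequality gives
\[
 \|K\|_2\le2\beta^D\|R^{>D}\|_4\le2\beta^D\|R^{>D}\|_2^{1/3}\|R^{>D}\|_8^{2/3}\le4\beta^{2D}r^{1/6}(2/L)^{D/6}\le r\,2^{-D}.
\]
Hence $\theta\le r^22^{-D}$.
\end{proof}

\section{Applications}\label{secApplications}
We now show that the relaxations of Section~\ref{secDescription} are optimal.
In both proofs, $n$ is sufficiently large and $M:=\lceil c_0\log(Nq)\rceil$.

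\subsection{Stable sets}
The hard graph is a conflict graph of partial assignments, as in Feige, Goldwasser, Lov\'asz, Safra \& Szegedy~\cite{FGLSS}.

\begin{thm}\label{thmStable}
Fix $\gamma\in(0,1)$ and $0<\varepsilon<(1-\gamma)/2$.
For all sufficiently large $n$, the following hold for the stable set problem.
\begin{enumerate}[(i)]
\item Every $n$-vertex graph has a relaxation of linear size at most $2^{n^\gamma}$ and gap at most $n^{(1-\gamma)/2+\varepsilon}$.
\item Some $n$-vertex graph has no relaxation of semidefinite size at most $2^{n^\gamma}$ and gap at most $n^{(1-\gamma)/2-\varepsilon}$, even if only $0/1$-weights are considered.
\end{enumerate}
\end{thm}
\begin{proof}
Part (i) is Proposition~\ref{propStable} with $\ell=\lfloor n^\gamma/\log^2n\rfloor$.

For part (ii), fix the constants $\delta:=\varepsilon/2$, $t:=\lceil1/\delta\rceil$, $\kappa:=4(t+1)$ and $k:=\kappa t$.
Let $q$ be the largest prime with $q^k\le n^{(1-\gamma)/2-\delta}$, and put $g:=q^k$ and $N:=k\lfloor n^{\gamma+\delta}/k\rfloor$.
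Then
\[
 g=\Theta(n^{(1-\gamma)/2-\delta})\qquad\text{and}\qquad q^\kappa=g^{1/t}\le n^{\delta/2}.
\]
Lemma~\ref{lemSystem} provides $m=gN$ sets $T_j$, with $D=\Omega(n^{\gamma+\delta/2})$.
For uniformly random $b_1,\dots,b_m$ and fixed $z$, the number $\sat(z)$ is binomial with mean $Nq^\kappa$.
Since $q^N2^{-6Nq^\kappa}<1$, we can fix the $b_j$ so that $\sat(z)\le6Nq^\kappa$ for all $z$.

The vertices of our graph are the triples $(j,\pi,a)$ with $j\in[m]$, $\pi\in[M]^{T_j}$ and $a\in\F^{T_j}$.
Such a triple stands for the partial assignment that sets $x_{i,\pi_i}=a_i$ for all $i\in T_j$.
Two vertices are adjacent if they give different values to some variable.
There are $mM^kq^k=g^2NM^k\le n^{1-\delta}M^k\le n$ vertices, because $M=O(\log n)$.
We add isolated vertices to reach $n$.

For each $x$, the triples that agree with $x$ form a stable set $I_x$.
For each $(p,w)$, let
\[
 U_{p,w}:=\{(j,p|_{T_j},a):j\in[m],\ a-w|_{T_j}\in b_j+C\}.
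\]
Then $|I_x\cap U_{p,w}|=\sat(x_p-w)$.
Every stable set of triples is contained in some $I_x$, so stable subsets of $U_{p,w}$ have at most $6Nq^\kappa$ vertices.

Let $Q$ be a relaxation with semidefinite size $r$ and gap at most $n^{(1-\gamma)/2-\varepsilon}$.
For every $y\in Q$ and all $(p,w)$,
\[
 \sum_{v\in U_{p,w}}y_v\le6Nq^\kappa\,n^{(1-\gamma)/2-2\delta}\le\frac m2.
\]
Dividing these inequalities by $m$ and evaluating their slacks at the sets $I_x$, we obtain the pattern matrix of $f:=\frac12-\frac1m\sat$.
In particular, $f$ takes values in $[0,1]$.
By Lemma~\ref{lemFactor}, this matrix has a factorization of order $r+1$.
As $\pE f=-1/2$, Theorem~\ref{thmLifting} gives $r+1\ge2^{(D-1)/2}$, and so $r>2^{n^\gamma}$.
\end{proof}

Taking $\gamma$ small, we see that the exponent in the $O(\sqrt n)$ bound of~\cite{BFPS} cannot be improved.

\begin{cor}
For every $\varepsilon\in(0,1/2)$ and all sufficiently large $n$, there is an $n$-vertex graph for which every relaxation of the stable sets with gap at most $n^{1/2-\varepsilon}$ has semidefinite size greater than $2^{n^\varepsilon}$.
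\end{cor}
\begin{proof}
Apply Theorem~\ref{thmStable} with $\varepsilon$ and $\varepsilon/2$ in place of $\gamma$ and $\varepsilon$.
\end{proof}

\subsection{Set cover}
Next, we combine Theorem~\ref{thmLifting} with the partition systems of Lund \& Yannakakis~\cite{LY} and Feige~\cite{Fei}.

\begin{thm}\label{thmCover}
Fix $\gamma\in(0,1)$ and $0<\varepsilon<1-\gamma$.
For all sufficiently large $n$, the following hold for set cover instances with $n$ elements and at most $2^{\log^{10}n}$ sets.
\begin{enumerate}[(i)]
\item Every instance has a relaxation of linear size at most $2^{n^\gamma}$ and gap at most $(1-\gamma+\varepsilon)\ln n$.
\item Some instance has no relaxation of semidefinite size at most $2^{n^\gamma}$ and gap at most $(1-\gamma-\varepsilon)\ln n$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (i) is Proposition~\ref{propCover} with $\ell=\lfloor n^\gamma/\log^{11}n\rfloor$.

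For part (ii), put $\delta:=\varepsilon/4$, $h:=\lceil4/\delta\rceil$ and
\[
 k:=\lceil\log^3n\rceil,\quad N:=k\lfloor n^{\gamma+\delta}/k\rfloor,\quad u:=\lfloor n^{1-\gamma-2\delta}\rfloor,\quad\lambda:=(1-\delta/2)h\ln u.
\]
Let $q$ be a prime between $2^k$ and $2^{k+1}$, so that $M=O(k)$.
Lemma~\ref{lemSystem} with $t=g=1$ and $\kappa=8$ provides $m=N$ sets $T_j$, with $D=\lfloor N/(40k^4)\rfloor$.

\emph{Right-hand sides.}
Let $\agr_j(z)$ be the largest number of coordinates in which $z|_{T_j}$ agrees with a word of $b_j+C$.
For uniformly random $b_j$ we have $\E q^{\agr_j(z)}\le|C|\,(2-1/q)^k\le q^9$.
By Markov's inequality, $\sum_j\agr_j(z)\ge11N$ has probability at most $q^{-2N}$.
So we can fix the $b_j$ such that
\begin{equation}\label{eqAgreement}
 \sum_j\agr_j(z)<11N\qquad\text{for all }z\in\F^N.
\end{equation}

\emph{Partitions.}
For each $v\in\F^M$, choose an independent random map $\sigma_v:[u]\to[h]$.
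Consider at most $\lambda$ pairs $(v,a)\in\F^M\times[h]$ with distinct first entries.
Each point of $[u]$ avoids all the corresponding classes $\sigma_v^{-1}(a)$ with probability at least $(1-1/h)^\lambda\ge e^{-\lambda/(h-1)}\ge u^{\delta/4-1}$.
Thus the classes cover $[u]$ with probability at most $\exp(-u^{\delta/4})$.
There are at most $(hq^M+1)^\lambda=\exp(\log^{O(1)}n)$ such families of pairs, so we can fix the maps such that none of these families covers $[u]$.

\emph{The instance.}
A \emph{test} is a tuple $(i,j_1,\dots,j_h)$ with $i\in T_{j_1}\cap\dots\cap T_{j_h}$, where repetitions are allowed.
The elements are the pairs consisting of a test and a point $e\in[u]$.
There are at most $N(6k)^hu\le n$ of them, and we duplicate one to reach $n$.
The sets are indexed by the pairs $(j,y)$ with $j\in[N]$ and $y\in(\F^M)^{T_j}$, so there are $2^{O(\log^9n)}$ of them.
The set $(j,y)$ contains the element $(i,j_1,\dots,j_h,e)$ if $i\in T_j$ and $j_a=j$ for $a=\sigma_{y_i}(e)$.
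For each $x$, the $N$ sets $(j,x|_{T_j})$ form a cover $\mathcal C_x$.

Given $(p,w)$, the \emph{word} of $(j,y)$ is $(y_{i,p_i}-w_i)_{i\in T_j}$.
We give $(j,y)$ cost $1$ if its word lies in $b_j+C$, and cost $H:=N\ln n$ otherwise.
Then $\mathcal C_x$ costs $N+(H-1)(N-\sat(x_p-w))$.

\emph{Every cover costs more than $(1-\delta)N\ln u$.}
Suppose that some cover does not.
It uses only sets of cost $1$.
Let $\mathcal L_j$ be the list of all $y$ for which it uses $(j,y)$.
Draw a test by choosing $i$ with probability proportional to the number of $T_j$ that contain it, and then choosing $j_1,\dots,j_h$ independently and uniformly among those indices $j$.
Each $(i,j_a)$ is uniform among the $Nk$ incidences, so each $j_a$ is uniform in $[N]$.
By Markov's inequality, $\sum_a|\mathcal L_{j_a}|\le\lambda$ with probability at least $\delta/2$.

The classes $\sigma_{y_i}^{-1}(a)$ with $a\in[h]$ and $y\in\mathcal L_{j_a}$ cover $[u]$.
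If there are at most $\lambda$ of them, the choice of the partitions forces $y_i=y'_i$ for some $y\in\mathcal L_{j_a}$ and $y'\in\mathcal L_{j_{a'}}$ with $a\ne a'$.
By symmetry, with probability at least $\delta/h^2$, the lists $\mathcal L_{j_1}$ and $\mathcal L_{j_2}$ have size at most $\lambda$ and contain members that agree at $i$.

For each $j$ independently, let $c^j\in b_j+C$ be the word of a random member of $\mathcal L_j$, or any word of $b_j+C$ if the list is empty.
Then $c^{j_1}_i=c^{j_2}_i$ with probability at least $\delta/(h\lambda)^2$.
For each $i$ that lies in some $T_j$, set $z_i:=c^j_i$ for a uniformly random such $j$, and set the other entries of $z$ to zero.
The expectation of $\sum_j\agr_j(z)$ is at least $Nk\delta/(h\lambda)^2$.
This exceeds $11N$ because $\lambda=O(\log n)$, contradicting~\eqref{eqAgreement}.

\emph{Conclusion.}
Let $Q$ be a relaxation with semidefinite size $r$ and gap at most $(1-\gamma-\varepsilon)\ln n$.
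For all $(p,w)$, every point of $Q$ has cost at least
\[
 \frac{(1-\delta)N\ln u}{(1-\gamma-4\delta)\ln n}\ge N+1.
\]
Dividing these inequalities by $NH$ and evaluating their slacks at the covers $\mathcal C_x$, we obtain the pattern matrix of
\[
 f:=\frac{(H-1)(N-\sat)-1}{NH}.
\]
This function takes values in $[0,1]$, and $\pE f=-1/(NH)$.
Lemma~\ref{lemFactor} and Theorem~\ref{thmLifting} give $r+1\ge2^{D/2}/\sqrt{NH}$, and so $r>2^{n^\gamma}$.
\end{proof}

\section{Concluding remarks}
For stable set and for set cover, evaluating a Boolean formula on the cube gives the best gap that any semidefinite relaxation of the same size $2^{n^\gamma}$ can guarantee, up to lower-order terms.
In the case of set cover, the optimal relaxations are exactly the levels of the hierarchy of~\cite{FHW}.
We close with three questions.

\begin{enumerate}
\item Our lower bound for polynomial-size relaxations of stable set is $n^{1/2-o(1)}$.
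Is the best gap within a polylogarithmic factor of $\sqrt n$, and do semidefinite relaxations beat linear ones at that scale?

\item Does Theorem~\ref{thmCover}(ii) hold with polynomially many sets?
Our proof needs constraints on polylogarithmically many variables, and has one set for each assignment to their blocks.

\item The hard instances are obtained by random choices.
Can they be made explicit without losing in the exponent?
\end{enumerate}

\end{document}
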